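\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\I}{{\rm i}}
\newcommand{\E}{{\rm e}}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbT}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\bfe}{\mathbf e}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Two-level Toeplitz systems can be solved\\ at the cost of inverting one dense block}
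\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A convolution restricted to an $n\times n$ grid is a block Toeplitz matrix with Toeplitz blocks, of order $N=n^2$. The fastest general solvers use the displacement structure of only one of the two levels and need about $N^{(\omega+1)/2}$ operations, where $\omega$ is an exponent for matrix multiplication. Whether the second level can lower this exponent is a long-standing question. We show that it can: every such system can be solved deterministically in $N^{\omega/2}$ bit operations, and each further right-hand side in $N$, up to factors polylogarithmic in the size, the condition number and the accuracy. The entries are arbitrary. Conversely, every dense system of order $n$ reduces to a two-level Toeplitz system of order $O(n^2)$, so a smaller exponent would give a faster solver for all linear systems. The algorithm expands the cut-off to the grid in Stieltjes kernels, which act on Fourier coefficients through short recurrences, and so turns the system into a 5-point stencil. It extends to any number of levels, to index sets such as polygons and disks, and to determinants, regularised least squares and Hermitian eigenvalues.
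\end{abstract}

\section{Introduction}

The subject of this paper is the {\it multilevel Toeplitz system}
\[
Tu=b,\qquad T=[t_{x-y}]_{x,y\in\Lambda},\qquad \Lambda\subseteq\{0,\ldots,n-1\}^d,
\]
where the $t_x$ are arbitrary complex numbers. The main case is $d=2$ with $\Lambda$ the whole square. Then $T$ has order $N=n^2$ and is an $n\times n$ block Toeplitz matrix with $n\times n$ Toeplitz blocks. These systems arise in image deblurring, in the statistics of stationary random fields and in integral equations of convolution type. The fast Fourier transform (FFT) applies $T$ in $O(n^d\log n)$ operations. The difficulty is to invert it.

We scale $T$ and name the relevant parameters as follows:
\begin{equation}\label{eq:params}
\sum_x|t_x|\le1,\qquad \|T^{-1}\|\le\kappa,\qquad L:=\log(n\kappa/\varepsilon).
\end{equation}
Here $n\ge2$, the tolerance is $0<\varepsilon\le1/2$, the bound $\kappa$ is given, and norms are Euclidean. If the $t_x$ that occur in $T$ are scaled so that their moduli sum to one, then $\|T^{-1}\|$ is within a factor $(2n)^d$ of the condition number. We fix any $\omega\in(2,3]$ for which a recursive bilinear algorithm with rational coefficients multiplies $k\times k$ matrices in $O(k^\omega)$ operations. Thus $\omega=3$ describes classical arithmetic, and $\omega=2.372$ is allowed \cite{VXXZ}.

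For $d=1$ there are many solvers of nearly linear cost, for example \cite{BA,Morf,MRT,CGSXZ,XXG}. They rest on {\it displacement structure} \cite{KKM}: $T$ commutes with the shift up to a term of rank two. On a square there is one such equation for each direction, of rank at most $2n$. Using one of them, the block Levinson algorithm takes $O(n^5)$ operations \cite{Akaike}, and using the Toeplitz form of the blocks improves only the constant \cite{WK}. The best general bound known to us is that of Bostan, Jeannerod and Schost \cite{BJS}, who solve systems of displacement rank $\alpha$ in $\alpha^{\omega-1}N$ operations up to logarithms. On a square this is $n^{\omega+1}$, and it holds equally when the blocks have no structure at all.

The problem of profiting from both levels is discussed in \cite{KMS,OOT}. Faster methods are available under extra hypotheses, such as low Kronecker rank \cite{OOT} or a kernel that is smooth away from the origin \cite{HY}. Unpreconditioned Krylov methods have convergence bounds that are polynomial in $\kappa$, and circulant preconditioners lose the spectral clustering that they provide for one level \cite{ST}.

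Our method resembles an idea that Olver \cite{Olver} used for a different purpose, the evaluation of Newtonian potentials. Multiplication by the denominator of the Stieltjes kernel $1/(z-x_1-\I x_2)$ is sparse in a tensor product basis of orthogonal polynomials. Consequently the Legendre moments $S$ of this singular kernel obey a 5-point recurrence, which is the Sylvester equation
\begin{equation}\label{eq:olver}
(zI-B)S-\I SB^\top=4\bfe_0\bfe_0^\top
\end{equation}
with $B$ tridiagonal \cite[Lemma 4.1]{Olver}. A Toeplitz matrix also contains a singular function. It is a convolution, which is diagonal in the Fourier basis, combined with the discontinuous cut-off $\one_\Lambda$. We build the cut-off from $O(L^2)$ Stieltjes kernels, each of which acts on Fourier coefficients through a recurrence of the same kind as \eqref{eq:olver}. We do not run these recurrences, but keep them as equations. The outcome is a sparse system on the grid of frequencies, in which the data $t_x$ enter only the diagonal blocks.

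Theorem~\ref{thm:main} deduces that, for fixed $d\ge2$, the system $Tu=b$ can be solved to relative error $\varepsilon$ in
\[
n^{\omega(d-1)}L^{O(1)}\ \text{bit operations},
\]
and each further right-hand side in $n^{2(d-1)}L^{O(1)}$. The set $\Lambda$ may be a box, or any set defined by boundedly many polynomial inequalities as in Definition~\ref{def:tame}. Omitting logarithms, the comparison for boxes is:
\begin{center}
\begin{tabular}{lcc}
 & one level \cite{BJS} & Theorem~\ref{thm:main}\\ \hline
$d=2$, $\omega=3$ & $N^2$ & $N^{3/2}$\\
$d=2$, $\omega=2.372$ & $N^{1.686}$ & $N^{1.186}$\\
$d=3$, $\omega=2.372$ & $N^{1.915}$ & $N^{1.582}$
\end{tabular}
\end{center}
For two levels the cost is thus that of inverting a single dense $n\times n$ matrix, up to powers of $L$. Theorem~\ref{thm:lower} shows that an arbitrary dense system of order about $n/2$ can be hidden in $T$. Hence the exponent cannot be lowered unless all linear systems can be solved faster, and in particular a two-level solver of nearly linear cost would solve dense systems in nearly quadratic time.

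Several ingredients have precedents. The one-level solvers of \cite{MRT,CGSXZ,XXG} also approximate the matrix after a Fourier transform, following the passage to Cauchy-like form in \cite{GKO}, and the same strategy applies to nonuniform Fourier matrices \cite{WEB}. They compress off-diagonal blocks, where we approximate the cut-off. Rank-structured matrices are embedded in larger sparse ones in \cite{CDGLP}. Pole expansions of a step function are combined with sparse elimination in electronic structure theory \cite{LLYE,LLYCE}. The elimination itself is nested dissection \cite{George,LRT,PR}.

The remaining sections are organised in this way:

\medskip
\noindent{\it Section~\ref{sec:intervals}}: We express the cut-off to an interval through Stieltjes kernels that obey a three-term recurrence.

\noindent{\it Section~\ref{sec:squares}}: We separate $T$ into a circulant and a cut-off, and extend the expansion to squares, boxes and curved sets.

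\noindent{\it Section~\ref{sec:sparse}}: The recurrences are assembled into one sparse system, whose conditioning we control.

\noindent{\it Section~\ref{sec:computation}}: We solve this system with $O(L)$ bits of precision, which proves the main theorem, and give applications.

\noindent{\it Section~\ref{sec:dense}}: We reduce dense systems to two-level Toeplitz systems.

\noindent{\it Section~\ref{sec:conclusion}}: We list the questions that remain.

\begin{remark}
The algorithm of \cite{BJS} is exact, and its count of field operations does not involve $\kappa$. Ours is a numerical algorithm over $\bbC$, as are those of \cite{MRT,CGSXZ,XXG}. It has the exponents in the table whenever $\log(\kappa/\varepsilon)=n^{o(1)}$.
\end{remark}

\section{Cut-offs and Stieltjes kernels on intervals}\label{sec:intervals}

Let $M$ be the power of two with $4n\le M<8n$, and let $\bbT=\bbZ/M\bbZ$. On $\bbT^d$ we use the unitary Fourier transform
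\[
\hat u_k=M^{-d/2}\sum_{x\in\bbT^d}u_x\,\E^{-2\pi\I k\cdot x/M},\qquad k\in\bbT^d.
\]
In this section $d=1$. We describe the interval by the sign of a trigonometric polynomial of degree one. Put
\begin{equation}\label{eq:q}
c=\frac{n-1}2,\qquad \varphi(x)=\frac{2\pi(x-c)}M,\qquad
q(x)=\frac12\Big(\cos\varphi(x)-\cos\frac{\pi n}M\Big).
\end{equation}

\begin{proposition}\label{prop:interval}
We have $1/(8M)\le|q(x)|\le1$ on $\bbT$, and $q(x)>0$ exactly when $x\in\{0,\ldots,n-1\}$.
\end{proposition}

\begin{proof}
Let $a\in[0,\pi]$ be the distance from $\varphi(x)$ to $2\pi\bbZ$, and let $a_0=\pi n/M\in(\pi/8,\pi/4]$. Then $a<a_0$ exactly on the stated interval. Since $Ma/\pi$ is an integer with the parity of $n-1$, we have $|a-a_0|\ge\pi/M$. Now
\[
q(x)=\sin\frac{a_0+a}2\,\sin\frac{a_0-a}2 .
\]
The first factor is at least $\sin(\pi/16)\ge1/8$, and the second has modulus at least $\sin(\pi/(2M))\ge1/M$.
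\end{proof}

For $z\notin\bbR$, multiplication by the Stieltjes kernel $1/(q-z)$ is dense in the Fourier basis. However, if $v=y/(q-z)$, then clearing the denominator gives the three-term recurrence
\begin{equation}\label{eq:threeterm}
\beta\hat v_{k-1}+(\beta_0-z)\hat v_k+\bar\beta\hat v_{k+1}=\hat y_k,
\qquad \beta=\tfrac14\E^{-2\pi\I c/M},\quad \beta_0=-\tfrac12\cos\frac{\pi n}M .
\end{equation}
The cut-off to the interval is $(1+\sgn q)/2$, and the sign is a Stieltjes integral:
\[
\sgn\sigma=\frac1\pi\int_0^\infty\Big(\frac1{\sigma-\I\tau}+\frac1{\sigma+\I\tau}\Big)\,{\rm d}\tau .
\]
We discretise it by the trapezium rule in $\log\tau$, a classical device (cf.~\cite{Stenger}).

\begin{lemma}\label{lem:sign}
For $\delta,\eta\in(0,1)$ define
\[
h=\frac{\pi^2}{\log(16/\eta)},\qquad
J=\Big\lceil\frac1h\log\frac4{\delta\eta}\Big\rceil,\qquad
Z=\{\pm\I\E^{jh}:|j|\le J\},\qquad
r(\sigma)=\frac h\pi\sum_{z\in Z}\frac{|z|}{\sigma-z}.
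\]
Then $r$ is real on $\bbR$ and satisfies $|r|\le1+\eta$ there, and
\[
|r(\sigma)-\sgn\sigma|\le\eta\qquad\text{for }\delta\le|\sigma|\le1 .
\]
\end{lemma}

\begin{proof}
Pairing conjugate poles shows that $r$ is real and odd, with
\[
r(\E^a)=\frac h\pi\sum_{|j|\le J}\sech(jh-a).
\]
The Fourier transform of $\sech$ is $\pi\sech(\pi\xi/2)$, so Poisson summation gives
\[
\frac h\pi\sum_{j\in\bbZ}\sech(jh-a)=1+2\sum_{k\ge1}\sech\frac{\pi^2k}h\,\cos\frac{2\pi ka}h .
\]
This differs from $1$ by at most $4\sum_{k\ge1}(\eta/16)^k\le\eta/2$. The terms on the left are positive, which proves $|r|\le1+\eta$. If $|a|\le\log(1/\delta)$, the terms with $|j|>J$ contribute at most
\[
\frac{4h}{\pi\delta}\sum_{j>J}\E^{-jh}\le\frac4{\pi\delta}\E^{-Jh}\le\frac\eta\pi .\qedhere
\]
\end{proof}

Whenever $\log(1/\delta)$ and $\log(1/\eta)$ are $O(L)$, the definitions give
\begin{equation}\label{eq:poles}
|Z|=O(L^2),\qquad h<4,\qquad |z|^{\pm1}\le\E^{O(L)}\quad\text{for }z\in Z.
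\end{equation}

\section{Toeplitz matrices and cut-offs on squares and other domains}\label{sec:squares}

From here on $d\ge2$. We allow the following index sets.

\begin{definition}\label{def:tame}
Fix an integer $s_0$. A nonempty set $\Lambda$ is {\it admissible} if it consists of the points of $\{0,\ldots,n-1\}^d$ that satisfy a given Boolean combination of at most $s_0$ inequalities $p(x)>0$. Each $p$ is a polynomial of degree at most $s_0$ with integer coefficients of modulus at most $n^{s_0}$.
\end{definition}

Examples are boxes, the triangle $x_1+x_2<n$, lattice polygons with boundedly many sides, and disks, balls and annuli centred at lattice points. Implied constants depend only on $d$, $s_0$ and $\omega$.

\subsection{Separating the cut-off}
Set $t_x=0$ unless $\|x\|_\infty<n$, and regard $t$ as a function on $\bbT^d$. The circulant $C=[t_{x-y}]_{x,y\in\bbT^d}$ has $T$ as its principal submatrix on $\Lambda$. It commutes with the shifts in all $d$ directions, and
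\[
\widehat{Cu}=\Theta\hat u,\qquad \Theta=\diag\Big(\sum_xt_x\E^{-2\pi\I k\cdot x/M}\Big)_{k\in\bbT^d},\qquad \|C\|\le1 .
\]

\begin{proposition}\label{prop:H}
Let $P=\diag(\one_\Lambda)$ and $H=I+(C-I)P$. Then $\det H=\det T$ and $\|H^{-1}\|\le3\kappa$. If $b$ is extended by zero to $\bbT^d$ and $Hu=b$, then
\[
u|_\Lambda=T^{-1}b,\qquad \|u\|\le\sqrt2\,\|T^{-1}b\| .
\]
\end{proposition}

\begin{proof}
List $\Lambda$ first, and let $C'$ be the block of $C$ with rows outside $\Lambda$ and columns in $\Lambda$. Then
\[
H=\begin{pmatrix}T&0\\C'&I\end{pmatrix},\qquad
H^{-1}=\begin{pmatrix}T^{-1}&0\\-C'T^{-1}&I\end{pmatrix}.
\]
The claims follow from $\|C'\|\le1$ and $\kappa\ge1$.
\end{proof}

\subsection{Recurrences for the cut-off}
A real trigonometric polynomial of degree $w$ is a real function on $\bbT^d$ of the form $\sum_{\|j\|_\infty\le w}\beta_j\E^{2\pi\I j\cdot x/M}$. Multiplication by it acts on Fourier coefficients as the Hermitian matrix
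\[
(Q\hat v)_k=\sum_{\|j\|_\infty\le w}\beta_j\hat v_{k-j}.
\]
Applying the associated Stieltjes kernel to $y$ therefore amounts to the recurrence
\begin{equation}\label{eq:stencil}
(Q-zI)\hat v=\hat y .
\end{equation}
For example, take $d=2$ and the function $q(x_1)+q(x_2)$, and write the coefficients as matrices. Then \eqref{eq:stencil} is the Sylvester equation $(B-zI)\hat V+\hat VB^\top=\hat Y$, with $B$ the periodic tridiagonal matrix from \eqref{eq:threeterm}. This is the Fourier counterpart of \eqref{eq:olver}.

Every admissible set can be described by trigonometric polynomials of low degree.

\begin{lemma}\label{lem:describe}
Let $\Lambda$ be admissible. There are real trigonometric polynomials $q_1,\ldots,q_s$ of degree $w=O(\log n)$ with $s\le d+s_0$ and $|q_i|\le1$, a number $\delta\ge n^{-O(1)}$, and a multilinear polynomial
\[
f(\sigma)=\sum_{S\subseteq\{1,\ldots,s\}}c_S\prod_{i\in S}\sigma_i,\qquad |c_S|\le1,
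\]
with the following property. If $x\in\bbT^d$, and $\sigma\in\bbR^s$ satisfies $\sigma_i=\sgn q_i(x)$ for every $i$ with $|q_i(x)|\ge\delta$, then $f(\sigma)=\one_\Lambda(x)$. For the whole box we can take $s=d$ and $w=1$.
\end{lemma}

\begin{proof}
For $i\le d$ put $q_i(x)=q(x_i)$, with $q$ from \eqref{eq:q}.

To treat the inequalities we first approximate the coordinates. Let $a_m$ be the Taylor polynomial of $\arcsin$ of degree $m$, and for $x\in\bbT$ set
\[
\xi(x)=c+\frac M{2\pi}\,a_m(\sin\varphi(x)).
\]
This is a trigonometric polynomial of degree $m$. The Taylor coefficients of $\arcsin$ are nonnegative and sum to $\pi/2$, so $|\xi|\le M$ on $\bbT$. For $0\le x<n$ we have $|\varphi(x)|\le\pi/4$, and hence $|\xi(x)-x|\le M2^{-m/2}$.

Let $p>0$ be one of the inequalities. At integer points it is equivalent to $2p-1>0$, and $|2p-1|\ge1$. On $[-M,M]^d$ both $2p-1$ and its gradient are bounded by some $R=n^{O(1)}$. We associate with $p$ the function
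\[
q_i(x)=R^{-1}\big(2p(\xi(x_1),\ldots,\xi(x_d))-1\big),\qquad i>d .
\]
It is bounded by $1$ on $\bbT^d$ and has degree at most $s_0m$. For a suitable $m=O(\log n)$ it is within $1/(2R)$ of $(2p(x)-1)/R$ on the box. There it has the sign of $2p(x)-1$ and modulus at least $1/(2R)$. Put $\delta=\min\{1/(8M),1/(2R)\}$.

Let $f_0$ be the multilinear polynomial that equals the truth value, $0$ or $1$, of the Boolean combination at each sign vector $(\sigma_{d+1},\ldots,\sigma_s)$. Put
\[
f=f_0\prod_{i\le d}\frac{1+\sigma_i}2 .
\]
Each $c_S$ is the mean of $f(\sigma)\prod_{i\in S}\sigma_i$ over $\{\pm1\}^s$, so $|c_S|\le1$. If $x$ is in the box, all $|q_i(x)|\ge\delta$ and the claim holds by construction. If it is not, Proposition~\ref{prop:interval} gives $q_i(x)\le-\delta$ for some $i\le d$. Then $\sigma_i=-1$ and $f(\sigma)=0$.
\end{proof}

\begin{corollary}\label{cor:cutoff}
With $r$ from Lemma~\ref{lem:sign}, let $\tilde P$ be multiplication by $f(r(q_1),\ldots,r(q_s))$. Then $\|\tilde P-P\|\le C_0\eta$, where $C_0\ge1$ depends only on $s$.
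\end{corollary}

\begin{proof}
Fix $x$. Take $\sigma_i=\sgn q_i(x)$ if $|q_i(x)|\ge\delta$, and $\sigma_i=r(q_i(x))$ otherwise. Then $f(\sigma)=\one_\Lambda(x)$ and $|\sigma_i-r(q_i(x))|\le\eta$ for all $i$. Both vectors lie in $[-2,2]^s$, where the gradient of $f$ is bounded in terms of $s$.
\end{proof}

\section{Recasting as a sparse system}\label{sec:sparse}

We now fix
\[
\eta=\frac{\varepsilon}{48\,C_0\,\kappa M^d},
\]
so that \eqref{eq:poles} holds, and treat each intermediate quantity in the application of $\tilde P$ as an unknown. Write $y_\emptyset=u$. For each nonempty $S\subseteq\{1,\ldots,s\}$ let $i(S)=\max S$ and $S^-=S\setminus\{i(S)\}$, and introduce arrays $y_S$ and $v_{S,z}$, $z\in Z$, on $\bbT^d$. With $Q_i$ the matrix of $q_i$ in the Fourier basis, consider the square system
\begin{subequations}\label{eq:system}
\begin{align}
\hat u+(\Theta-I)\sum_Sc_S\,\hat y_S&=\hat b,\label{eq:sysa}\\
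|z|^{-1}(Q_{i(S)}-zI)\,\hat v_{S,z}-\hat y_{S^-}&=0,&&S\ne\emptyset,\ z\in Z,\label{eq:sysb}\\
\hat y_S-\frac h\pi\sum_{z\in Z}\hat v_{S,z}&=0,&&S\ne\emptyset.\label{eq:sysc}
\end{align}
\end{subequations}
Call its matrix $A$. We say that a matrix is a {\it $(\nu,w)$-stencil} if it consists of $\nu\times\nu$ blocks indexed by $k,k'\in\bbT^d$, and a block vanishes when $k$ and $k'$ are at cyclic distance more than $w$ in some coordinate.

\begin{theorem}\label{thm:sparse}
The matrix $A$ is a $(\nu,w)$-stencil with $\nu=O(L^2)$ and $w=O(\log n)$. For the whole box it is a $(2d+1)$-point stencil. Moreover:
\begin{enumerate}
\item $A$ is invertible, and $\|A\|,\|A^{-1}\|\le\E^{O(L)}$.
\item The solution of \eqref{eq:system} satisfies $\|u|_\Lambda-T^{-1}b\|\le\frac\varepsilon2\|T^{-1}b\|$.
\item The number $\log|\det A|-\Gamma$ is within $\varepsilon/2$ of $\log|\det T|$, where
\[
\Gamma=\sum_{S\ne\emptyset}\ \sum_{z\in Z}\ \sum_{x\in\bbT^d}\log\frac{|q_{i(S)}(x)-z|}{|z|}.
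\]
\end{enumerate}
\end{theorem}

\begin{proof}
There are $\nu=1+(2^s-1)(|Z|+1)$ unknowns and equations at each frequency. Since $\Theta$ is diagonal, only the $Q_i$ couple different frequencies. For the whole box, $Q_i$ is the three-term recurrence \eqref{eq:threeterm} in direction $i$. This proves the statements on sparsity.

Partition $A$ into blocks $A_{11},A_{12},A_{21},A_{22}$, where the first index refers to \eqref{eq:sysa} and $\hat u$. Order the other unknowns by $|S|$, with the $v_{S,z}$ before the $y_S$ for each value of $|S|$. Then $A_{22}$ is block lower triangular with $2s$ diagonal blocks. Each is a direct sum of identities or of matrices $|z|^{-1}(Q_i-zI)$. Their inverses have norm at most $1$, because $Q_i$ is Hermitian and $z$ is imaginary. The off-diagonal part of $A_{22}$, and the blocks $A_{11},A_{12},A_{21}$, have norm $O(|Z|)$. Forward substitution through the $2s$ blocks gives $\|A_{22}^{-1}\|\le L^{O(1)}$. Also $\log|\det A_{22}|=\Gamma$, and $\|A\|\le\E^{O(L)}$ by \eqref{eq:poles}.

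Equations \eqref{eq:sysb} and \eqref{eq:sysc} say that $y_S=r(q_{i(S)})\,y_{S^-}$. Hence $y_S=\prod_{i\in S}r(q_i)\,u$ and $\sum_Sc_Sy_S=\tilde Pu$. The Schur complement $A_{11}-A_{12}A_{22}^{-1}A_{21}$ is therefore the matrix, in the Fourier basis, of
\[
\tilde H=I+(C-I)\tilde P=H(I+R),\qquad R=H^{-1}(C-I)(\tilde P-P).
\]
By Proposition~\ref{prop:H} and Corollary~\ref{cor:cutoff},
\[
\rho:=\|R\|\le6\kappa C_0\eta=\frac\varepsilon{8M^d}.
\]
Thus $\|\tilde H^{-1}\|\le6\kappa$, and the block inversion formula gives $\|A^{-1}\|\le\kappa L^{O(1)}$. This proves the first item.

For the second, $u=(I+R)^{-1}H^{-1}b$, so that
\[
\|u-H^{-1}b\|\le2\rho\|H^{-1}b\|\le3\rho\|T^{-1}b\|.
\]
Restricting to $\Lambda$ gives the claim. For the third,
\[
|\det A|=|\det A_{22}|\,|\det T|\,|\det(I+R)|.
\]
The $M^d$ singular values of $I+R$ lie in $[1-\rho,1+\rho]$, so the logarithm of the last factor has modulus at most $2\rho M^d\le\varepsilon/2$.
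\end{proof}

\section{Computation via nested dissection}\label{sec:computation}

A stencil can be eliminated by nested dissection \cite{George,LRT}. We work with the normal equations, so that no pivoting is needed. We include the argument because the analysis of rounding refers to its steps.

\begin{lemma}\label{lem:nd}
Let $A$ be an invertible $(\nu,w)$-stencil with $w\ge1$, and put $W=\nu wM^{d-1}$. In exact arithmetic, $O(W^\omega)$ operations produce $\det(A^*A)$ and a factorisation with which $A^{-1}$ is applied in $O(W^2\log M)$ operations.
\end{lemma}

\begin{proof}
The matrix $G=A^*A$ is a positive definite $(\nu,2w)$-stencil, and $A^{-1}=G^{-1}A^*$. Let $w'$ be the smaller of $M$ and the least power of two that is at least $2w$. Group the frequencies into cubical cells of side $w'$. The cells form a torus of side $\mu=M/w'$, each carries $\nu'=\nu w'^d$ unknowns, and $A$ and $G$ couple only cells at distance at most one in each coordinate. Forming $G$ costs $O(\mu^d\nu'^\omega)$.

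The {\it level} of a cell is the largest $\ell\le\log_2\mu$ such that $2^\ell$ divides one of its coordinates. An {\it $\ell$-cube} is a set of cells $2^\ell j+\{0,\ldots,2^\ell\}^d$, $j\in\bbZ^d$, taken modulo $\mu$. Let $G_\ell$ be the Schur complement of $G$ on the cells of level at least $\ell$. Listing the cells of level $\ell$ first, we have
\begin{equation}\label{eq:step}
G_\ell=\begin{pmatrix}E_\ell&F_\ell\\F_\ell^*&K_\ell\end{pmatrix},\qquad
G_{\ell+1}=K_\ell-F_\ell^*E_\ell^{-1}F_\ell .
\end{equation}

We claim that $G_\ell$ couples two cells only if they share an $\ell$-cube. This holds for $\ell=0$. Suppose it holds for some $\ell<\log_2\mu$. A cell of level $\ell$ lies in exactly one $(\ell+1)$-cube, in its interior, and this cube contains every $\ell$-cube that contains the cell. So $E_\ell$ is block diagonal, with one block for each $(\ell+1)$-cube, and eliminating a block changes only entries within its cube. This proves the claim for $\ell+1$.

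An $(\ell+1)$-cube contains $O(2^{\ell(d-1)})$ cells of level at least $\ell$. Step $\ell$ thus consists of $O((\mu/2^\ell)^d)$ products and positive definite inversions of order $O(\nu'2^{\ell(d-1)})$. The same is true of the last level, where $G_\ell=E_\ell$ is inverted as one block. Inverses and determinants cost no more than products \cite{BH}. Since $\omega(d-1)>d$, the total is
\[
O\Big(\sum_{\ell}(\mu/2^\ell)^d\big(\nu'2^{\ell(d-1)}\big)^\omega\Big)=O\big((\nu'\mu^{d-1})^\omega\big)=O(W^\omega).
\]
We obtain $G=\mathcal L\diag(E_\ell)\mathcal L^*$, where $\mathcal L$ is unit block lower triangular with $F_\ell^*E_\ell^{-1}$ below its $\ell$th diagonal block. Substitution uses each stored entry $O(1)$ times. The number of entries is the same sum with $\omega$ replaced by $2$, which is $O(W^2\log M)$ because $2(d-1)\ge d$.
\end{proof}

The normal equations square the condition number, but this only doubles the number of bits required. As in \cite{PR}, we invert the pivots by Newton's iteration.

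\begin{lemma}\label{lem:bits}
Let $A$ be the matrix of Theorem~\ref{thm:sparse}, and fix $c_1>0$. In fixed point arithmetic with $O(L)$ bits, $n^{\omega(d-1)}L^{O(1)}$ bit operations produce $\log|\det A|$ to within $\E^{-c_1L}$. They also produce a factorisation with which $A^{-1}$ is applied to a unit vector, to within $\E^{-c_1L}$, in $n^{2(d-1)}L^{O(1)}$ bit operations.
\end{lemma}

\begin{proof}
We form each matrix product exactly and then round it, keeping Hermitian matrices Hermitian. The multiplication algorithm has recursion depth $O(L)$, so after clearing denominators its intermediate numbers have $O(L)$ bits. All matrices have order $\E^{O(L)}$. With $O(L)$ bits we can therefore make the norm of each rounding error, including the initial error in $G$, at most $\gamma=\E^{-c_2L}$, where $c_2$ is as large a constant as we please. Choose a power of two $\chi=\E^{O(L)}$ such that the spectrum of $G$ lies in $[1/\chi,\chi]$.

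{\it Pivots.} Let $E$ be Hermitian with spectrum in $[1/(2\chi),2\chi]$. Start from $X_0=I/(2\chi)$ and let $X_{j+1}$ be the rounded value of $2X_j-X_jEX_j$. The residuals $\rho_j=\|I-EX_j\|$ satisfy
\[
\rho_0\le1-\frac1{4\chi^2},\qquad \rho_{j+1}\le\rho_j^2+2\chi\gamma .
\]
Take $\gamma\le1/(32\chi^3)$. While $\rho_j\ge1/2$, the quantity $1-\rho_j$ grows by a factor of at least $5/4$ at each step. Afterwards $\rho_{j+1}\le\rho_j/2+2\chi\gamma$. So $O(L)$ steps give a Hermitian $X$ with $\|I-EX\|\le5\chi\gamma$, and hence $\|X^{-1}-E\|\le20\chi^2\gamma$.

{\it Elimination.} Perform \eqref{eq:step} with such an $X_\ell$, computed block by block, in place of $E_\ell^{-1}$. The computed $G_{\ell+1}$ is the exact Schur complement of $G_\ell+\Delta_\ell$. Here $\Delta_\ell$ is the direct sum of $X_\ell^{-1}-E_\ell$ and a rounding error, so $\|\Delta_\ell\|\le20\chi^2\gamma$. Adding $\Delta_\ell$ to $G_\ell$ has the same effect as adding it to the corresponding trailing block of $G$. By induction, each computed $G_\ell$ is an exact Schur complement of a Hermitian matrix within $O(\chi^2\gamma\log M)$ of $G$. For large $c_2$ this matrix has spectrum in $[1/(2\chi),2\chi]$. So do its Schur complements and their principal submatrices, which justifies the next use of Newton's iteration. At the end we have exactly
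\[
G+\Delta=\mathcal L\mathcal D\mathcal L^*,\qquad \mathcal D=\diag(X_\ell^{-1}),\qquad \|\Delta\|=O(\chi^2\gamma\log M),
\]
where $\mathcal L$ is built from the blocks $F_\ell^*X_\ell$.

{\it Substitution.} The matrices $G+\Delta$ and $\mathcal D$ are positive definite, and they and their inverses have norm $O(\chi)$. It follows that $\|\mathcal L^{\pm1}\|=O(\chi)$. Rounding once per level during substitution amounts to perturbing the right-hand sides of the three systems with matrices $\mathcal L$, $\mathcal D$ and $\mathcal L^*$. The total error is at most $\chi^{O(1)}\gamma\log M$.

{\it Determinant.} We need the sum of $\log\det E$ over the dense pivot blocks $E$. Split $E$ into halves, perform one elimination step as above, and recurse on both the leading half and the computed Schur complement until they are scalars. For order $k$ this takes $O(k^\omega L)$ operations. The recursion has depth $O(L)$, so all spectra stay in $[1/(4\chi),4\chi]$ and the analysis above applies with $2\chi$ in place of $\chi$. A small Hermitian perturbation $\Delta'$ of such a matrix changes its log-determinant by $O(k\chi\|\Delta'\|)$. Summing over all steps bounds the error by $\E^{O(L)}\gamma$.

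A sufficiently large $c_2$ gives the stated accuracy. The operation counts are those of Lemma~\ref{lem:nd} multiplied by $L^{O(1)}$.
\end{proof}

Algorithm~\ref{alg:solve} collects the steps.

\begin{algorithm}
\caption{Solving $Tu=b$ and computing $\log|\det T|$}\label{alg:solve}
\begin{algorithmic}
\State Compute $\Theta$ from $t$ by an FFT on $\bbT^d$.
\State Construct $q_1,\ldots,q_s$ and $f$ by Lemma~\ref{lem:describe}, and the poles $Z$ by Lemma~\ref{lem:sign}.
\State Assemble the stencil $A$ of \eqref{eq:system} and form $G_0=A^*A$.
\For{each level $\ell$, in increasing order}
\State Eliminate the cells of level $\ell$ by \eqref{eq:step}, one cube at a time.
\EndFor
\State Solve \eqref{eq:system} by substitution, and recover $u$ from $\hat u$ by an inverse FFT.
\State \Return $u|_\Lambda$ and $\frac12\sum_\ell\log\det E_\ell-\Gamma$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
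Let $d\ge2$, let $\Lambda$ be admissible, and let $T=[t_{x-y}]_{x,y\in\Lambda}$ satisfy \eqref{eq:params}. A deterministic precomputation of
\[
n^{\omega(d-1)}L^{O(1)}
\]
bit operations yields $\log|\det T|$ to within $\varepsilon$. After it, for any unit vector $b$, a vector $u$ with
\[
\|u-T^{-1}b\|\le\varepsilon\|T^{-1}b\|
\]
is found in $n^{2(d-1)}L^{O(1)}$ bit operations. Only $O(L)$ bits of each entry of $t$ and $b$ are read. For the whole box and in exact arithmetic, the precomputation takes $O(n^{\omega(d-1)}L^{2\omega})$ operations.
\end{theorem}

\begin{proof}
The entries of $A$, the number $\Gamma$ and the transforms of $b$ and $\hat u$ are obtained to $O(L)$ bits from FFTs and elementary functions. This takes $n^dL^{O(1)}$ bit operations, and $d\le2(d-1)$. Theorem~\ref{thm:sparse} bounds the approximation errors by $\varepsilon/2$. Lemma~\ref{lem:bits} does the same for the rounding errors, where absolute accuracy suffices because $\|T^{-1}b\|\ge1$. The last statement is Lemma~\ref{lem:nd} with $w=1$ and $\nu=O(L^2)$.
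\end{proof}

The freedom in $\Lambda$ lets us treat rectangular and singular matrices, with no condition number in the bound.

\begin{corollary}\label{cor:ls}
Let $\Lambda,\Lambda'$ be admissible, and let $T=[t_{x-y}]_{x\in\Lambda',\,y\in\Lambda}$ with $\sum|t_x|\le1$. For $\|b\|=1$ and $0<\alpha\le1$, the minimiser of $\|Tu-b\|^2+\alpha^2\|u\|^2$ can be computed to within $\varepsilon$ in $n^{\omega(d-1)}\log^{O(1)}(n/(\alpha\varepsilon))$ bit operations.
\end{corollary}

\begin{proof}
Let $e=(2n,0,\ldots,0)$. The set $\Lambda'\cup(\Lambda+e)$ is admissible in the box of side $3n$, with a larger $s_0$. On this set the entries $\alpha\delta_{x,0}+t_{x+e}-\overline{t_{e-x}}$ define the Toeplitz matrix
\[
\begin{pmatrix}\alpha I&T\\-T^*&\alpha I\end{pmatrix}.
\]
It is $\alpha I$ plus a skew-Hermitian matrix, so its inverse has norm at most $1/\alpha$. For the right-hand side $(b,0)$, the second component $u$ of the solution satisfies $T^*(b-Tu)=\alpha^2u$ and so is the minimiser. Divide the matrix by $3$ and apply Theorem~\ref{thm:main} with tolerance $\alpha\varepsilon$.
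\end{proof}

Reflecting the column indices puts a multilevel Hankel matrix $[t_{x+y}]_{x,y\in\Lambda}$ in this form. If its inverse has norm at most $\kappa$, the minimiser is within relative error $\alpha^2\kappa^2$ of the exact solution. So Hankel systems, including those indexed by total degree, are also solved in $n^{\omega(d-1)}L^{O(1)}$ bit operations.

\begin{corollary}\label{cor:eig}
Let $\Lambda$ be admissible and let $T=[t_{x-y}]_{x,y\in\Lambda}$ be Hermitian, with $\sum|t_x|\le1$. For any $j$, the $j$th smallest eigenvalue $\lambda_j$ can be computed to within $\varepsilon$ in $n^{\omega(d-1)}\log^{O(1)}(n/\varepsilon)$ bit operations.
\end{corollary}

\begin{proof}
Let $N=|\Lambda|$, and take $r$ from Lemma~\ref{lem:sign} with $\delta=\varepsilon/4$ and $\eta=1/(4N)$. For $\lambda\in[-1,1]$ put $T_\lambda=(T-\lambda I)/2$ and $m(\lambda)=(N-\tr r(T_\lambda))/2$. By the lemma,
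\[
\#\{i:\lambda_i\le\lambda-2\delta\}-\tfrac18\ \le\ m(\lambda)\ \le\ \#\{i:\lambda_i<\lambda+2\delta\}+\tfrac18 .
\]
Suppose we know $m(\lambda)$ to within $1/8$. If the computed value is at least $j-1/2$ then $\lambda_j<\lambda+2\delta$, and otherwise $\lambda_j>\lambda-2\delta$. Bisection therefore needs $O(\log(1/\varepsilon))$ such values.

To find one, define $\psi_z(\tau)=\log|\det(T_\lambda+(\tau-z)I)|$ for real $\tau$. Then
\[
\tr r(T_\lambda)=\frac h\pi\sum_{z\in Z}|z|\,\psi_z'(0),\qquad |\psi_z''|\le\frac N{|z|^2}.
\]
Since $|z|^{\pm1}\le(n/\varepsilon)^{O(1)}$, it is enough to replace $\psi_z'(0)$ by a difference quotient whose step and evaluation tolerance are suitable powers of $\varepsilon/n$. The matrices $T_\lambda+(\tau-z)I$ are Toeplitz on $\Lambda$, and their inverses have norm at most $1/|z|$. After scaling, Theorem~\ref{thm:main} evaluates $\psi_z$ at the stated cost.
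\end{proof}

\section{Dense systems as two-level Toeplitz systems}\label{sec:dense}

It remains to show that the dense linear algebra in Algorithm~\ref{alg:solve} is unavoidable, even when $\Lambda$ is the whole square.

\begin{theorem}\label{thm:lower}
Let $\theta\ge2$. Suppose that every two-level Toeplitz system on $\{0,\ldots,n-1\}^2$ satisfying \eqref{eq:params} can be solved to relative error $\varepsilon$ in $n^\theta L^{O(1)}$ bit operations. Then every system with a matrix $X\in\bbC^{k\times k}$ satisfying $\|X\|\le1$ and $\|X^{-1}\|\le\kappa$ can be solved to relative error $\varepsilon$ in $k^\theta\log^{O(1)}(k\kappa/\varepsilon)$ bit operations.
\end{theorem}

\begin{proof}
Put $n=2k+1$, $\gamma=1/(10k^2)$ and $Y=\diag(I-X,I)\in\bbC^{2k\times2k}$. Define
\[
g(\xi,\zeta)=1+\gamma\Big(\xi^n+\zeta^n+\sum_{i,j=1}^{2k}Y_{ji}\,\xi^{n-i}\zeta^j\Big).
\]
The moduli of the coefficients of $g-1$ sum to at most $\gamma(2+2k^2+k)\le1/2$. Hence those of the power series $a=1/g$ sum to at most $2$. Multiplication by $g$ and by $a$, modulo $\xi^{n+1}$ and $\zeta^{n+1}$, is given by the mutually inverse matrices
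\[
V=[g_{x-y}],\qquad U=[a_{x-y}],\qquad x,y\in\{0,\ldots,n\}^2,
\]
where a coefficient with a negative index is zero. Both have norm at most $2$. Let $\mathcal I=\{1,\ldots,n\}^2$ and $\mathcal J=\{0,\ldots,n-1\}^2$, and consider the submatrices
\[
T=U[\mathcal I,\mathcal J],\qquad D=V[\mathcal J^c,\mathcal I^c].
\]
The first is a two-level Toeplitz matrix on the whole square, with $t_x=a_{x+(1,1)}$. If $D$ is invertible, block inversion shows that $T$ is too, and that
\begin{align}
T^{-1}&=V[\mathcal J,\mathcal I]-V[\mathcal J,\mathcal I^c]\,D^{-1}\,V[\mathcal J^c,\mathcal I],\label{eq:Tinv}\\
D^{-1}&=U[\mathcal I^c,\mathcal J^c]-U[\mathcal I^c,\mathcal J]\,T^{-1}\,U[\mathcal I,\mathcal J^c].\label{eq:Dinv}
\end{align}

We now compute $D$. With $i,j$ running from $1$ to $2k$, order its rows and columns as
\[
(n,j),\ (i,n),\ (n,0),\ (0,n),\ (n,n)\qquad\text{and}\qquad(0,j),\ (i,0),\ (0,0),\ (n,0),\ (0,n),
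\]
respectively. On the boundary of $\{0,\ldots,n\}^2$ the only nonzero coefficients of $g$ are $g_{00}=1$ and $g_{n0}=g_{0n}=\gamma$. Reading off the entries gives
\[
D=\gamma\begin{pmatrix}I&Y\\Y'&I\end{pmatrix}\oplus
\begin{pmatrix}\gamma&1&0\\\gamma&0&1\\0&\gamma&\gamma\end{pmatrix},
\qquad Y'_{ij}=Y_{n-j,\,n-i}.
\]
The last block has determinant $-2\gamma^2$. We have $Y'=\diag(I,I-X')$, where $X'$ is $X^\top$ with its rows and columns reversed. Therefore
\[
I-YY'=\diag(X,X').
\]
So $D$ is invertible, $\|D^{-1}\|\le k^{O(1)}\kappa$, and the leading $k\times k$ block of $D^{-1}$ is $\gamma^{-1}X^{-1}$.

By \eqref{eq:Tinv}, $\|T^{-1}\|\le k^{O(1)}\kappa$, so $T/2$ satisfies \eqref{eq:params} with a bound of this size. By \eqref{eq:Dinv}, applying $X^{-1}$ takes one solve with $T$ and three products with submatrices of $U$, which are done by FFT. A tolerance of $\varepsilon/(k\kappa)^{O(1)}$ suffices in each step. The entries of $U$ are found to this tolerance from $O(\log(k\kappa/\varepsilon))$ terms of $a=\sum_m(1-g)^m$, each of which costs one truncated FFT product. All work other than the solve with $T$ is $k^2\log^{O(1)}(k\kappa/\varepsilon)$.
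\end{proof}

\section{Conclusion}\label{sec:conclusion}

After a Fourier transform, a multilevel Toeplitz system becomes, to any prescribed accuracy, a stencil with polylogarithmically many unknowns per point. The reason is that the cut-off can be built from a few Stieltjes kernels, and these obey short recurrences. For two levels this places the cost, up to logarithmic factors, between that of solving a dense system of order $n$ and that of multiplying two matrices of order $n$.

Our results concern asymptotic complexity, and we have not implemented the algorithm. The factor $L^{2\omega}$ is large. A practical code would probably use Zolotarev's best approximation to the sign in place of Lemma~\ref{lem:sign}, and a sparse QR factorisation in place of the normal equations.

Two theoretical questions remain. For $d\ge3$ we have no reduction that matches the exponent $\omega(d-1)$: the matrix has only $O(n^d)$ parameters, too few to hold an arbitrary dense matrix of order $n^{d-1}$. Also, the expansion of the cut-off is analytic in nature, so the method does not say whether two-level systems can be solved exactly, for instance over a finite field, in about $n^\omega$ operations.

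\end{document}
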